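# Log-Sobolev inequality and a volume-independent spectral gap for the 2D Yang–Mills Langevin dynamic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalised Yang–Mills Langevin dynamic on the two-dimensional torus is hypercontractive, for every compact connected structure group and every coupling. If the group is semisimple, the log-Sobolev constant and the spectral gap stay of order one as the side $L$ of the torus grows. For all other groups the gap is of order $L^{-2}$. These results follow from a log-Sobolev inequality for the Villain lattice gauge theory whose constant depends on neither the lattice spacing nor the volume. The main step bounds the curvature by the Fisher information, using an exact integration by parts in which the Killing form appears. The other ingredients are a bound on the mutual information between horizontal and vertical holonomies, and Gross's ergodicity theorem for loop groups.

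## 1 Introduction

We prove a logarithmic Sobolev inequality (LSI) for the Langevin dynamic of two-dimensional Yang–Mills (YM) theory, with a constant independent of the volume when the structure group is semisimple. Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$. On the trivial $G$-bundle over the torus of side $L$, the YM measure and its Langevin dynamic are formally

$$\mu^L(\mathrm dA)\propto \exp\Big(-\int|F(A)|^2\Big)\mathrm dA,\qquad \partial_sA=-\mathrm d_A^*F(A)+\xi. \tag{1.1}$$

Here $A$ is a $\mathfrak g$-valued 1-form, $F(A)$ is its curvature, and $\xi$ is space-time white noise.

The measure was constructed in [Dri89, Sen97, Lév03, Lév06] and realised as a random distribution in [Che19]. Chandra, Chevyrev, Hairer and Shen [CCHS22] constructed the dynamic as a Markov process on gauge orbits. Chevyrev and Shen [CS26] then proved that $\mu^L$ is the unique invariant probability measure of this process and that the process is reversible. Their theorem gives no rate of convergence.

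Our main result, Theorem 2.1, strengthens it to hypercontractivity. In particular, variance and relative entropy decay exponentially. We also determine the order of the rate for large $L$: it is $1$ if $G$ is semisimple and $L^{-2}$ otherwise. The linearisation of (1.1) at $A=0$ has modes with relaxation time of order $L^2$ for every $G$. The uniform gap is therefore an effect of the nonlinearity.

We work on the lattice with the Villain action and prove an LSI that is uniform in the mesh and the volume (Theorem 2.3). The convergence theorem of [CS26] carries it to the continuum.

### 1.1 Difficulties and methods

1. Spatial correlations are explicit in two dimensions. The overlapping-block recursion of [Ces01, BCC02] therefore reduces the problem to a square of unit size with arbitrary boundary condition. The difficulty is to treat this square uniformly in the mesh. In the axial gauge, its columns are independent random walks on $G$, conditioned on the product of their endpoints. Without the conditioning, the martingale proof of the LSI on path space [CHL97] would apply. With it, that method produces an unbounded potential, as it does on loop spaces [Gro91, GM98].

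2. The potential is large near connections with large covariantly constant curvature. These are critical points of the action. They are stable for $\mathrm U(1)$ and unstable for semisimple $G$ [NO78, AB83]. Lemma 4.3 turns this instability into an inequality that holds at every scale, down to a single plaquette. Choosing the scale according to the Fisher information, we bound the entropy of one half of the square.

3. Repeated halving leaves one small square. There we show that the holonomies of horizontal lines and those of vertical lines are nearly independent given the boundary (Lemma 5.2). This yields a defective LSI.

4. The defect cannot be removed without using topology, since steps 2 and 3 also apply to $\mathrm{SO}(3)$, for which there are two topological sectors. We remove it with a weak Poincaré inequality, following [Aid98, RW01]. We derive that inequality from Gross's ergodicity theorem [Gro93], which requires simple connectivity.

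### 1.2 Related works and open problems

Shen, Zhu and Zhu [SZZ23] proved an LSI for lattice YM theory at strong coupling. The closest result to ours is due to Piazza and Shen [PS26]. They prove an LSI for the two-dimensional $\mathrm{SU}(N)$ Wilson action at every inverse coupling $\beta$, uniformly in the volume. Their constant diverges as $\beta\to\infty$, so it does not survive the continuum limit. They also show that for $\mathrm{SU}(4)$ it must diverge.

Bringmann, Cao, Hairer and Zhao [BCHZ26] obtain uniform-in-time bounds and a unique invariant measure for the more general YM–Higgs dynamic, on a fixed torus and at fixed couplings. Escape from YM connections is an ingredient of their proof too, by different methods. For recent work on the universality and regularity of the measure, see [DN26, CKM26].

Continuum LSIs are known for scalar theories [BB21, BD24]. To our knowledge, for non-Abelian YM theory in the continuum, neither an LSI at fixed $L$ nor a gap uniform in $L$ was known.

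Our constants are not explicit, and we do not treat $L\to0$. The decay estimates concern initial laws of finite entropy, not single orbits. It would be interesting to include Higgs fields, for which the random walk representation is lost.

## 2 Main results and preliminaries

### 2.1 Notation

Let $d=\dim G\ge1$, and fix an $\mathrm{Ad}$-invariant inner product on $\mathfrak g$. For $F\colon G\to\mathbb R$, define $\nabla F$ by
$$\langle\nabla F(x),Y\rangle=\partial_s|_{s=0}F(e^{sY}x).$$
The gradient for right multiplication is then $\mathrm{Ad}_x^{-1}\nabla F(x)$.

Brownian motion on $G$ solves $\mathrm dg=\circ\,\mathrm dB\,g$ with $g_0=1$, where $B$ is a standard Brownian motion in $\mathfrak g$. Its density $p_t$ with respect to the Haar probability measure is a symmetric class function. Constants $c,C>0$ may change from line to line. They depend only on $G$, the inner product, and parameters fixed in the statement at hand.

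We write $\mathrm{Ent}_\mu F=\mu(F\log F)-\mu(F)\log\mu(F)$. We use the standard properties of LSIs in [BGL14, Ch. 5]: tensorisation, the implied Poincaré inequality, the LSI for Haar measure, the Holley–Stroock perturbation lemma, and Rothaus's inequality
$$\mathrm{Ent}_\mu(f^2)\le \mathrm{Ent}_\mu\big((f-\mu f)^2\big)+2\,\mathrm{Var}_\mu f. \tag{2.1}$$
We also use the entropy inequality $\mu(F\varphi)\le\mathrm{Ent}_\mu F+\log\mu(e^\varphi)$ for probability densities $F$.

### 2.2 Lattice and continuum dynamics

A gauge field $U$ on $(\mathbb Z/n\mathbb Z)^2$ assigns an element of $G$ to each positively oriented edge. Gauge transformations act by $U^k(x,y)=k(x)U(x,y)k(y)^{-1}$. We write $U(\partial R)$ for the clockwise holonomy around a rectangle $R$. The Villain measure with plaquette area $t$, and its energy, are
$$\mu_{n,t}(\mathrm dU)\propto\prod_{\text{plaquettes }P}p_t(U(\partial P))\,\mathrm dU,\qquad \mathcal E(f)=\sum_e\mu_{n,t}(|\nabla_ef|^2).$$
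The lattice Langevin semigroup $P^{n,t}_s$ has Dirichlet form $\frac12\mathcal E$.

Apply the construction of [CCHS22, CS26] on the unit torus with the inner product $L^{-2}\langle\cdot,\cdot\rangle$. This gives a measure $\mu^L$ and a Markov process $X$ on the Polish space $\mathfrak O$ of gauge orbits. Let $P^L_s$ be the semigroup of $s\mapsto X_{s/L^2}$. After rescaling space, this is the dynamic (1.1).

A *loop observable* is a continuous conjugation-invariant function of the holonomies along finitely many dyadic lattice loops based at $0$. These functions form an algebra of bounded continuous functions that separates the points of $\mathfrak O$ [CS26, §2.5]. They are therefore dense in $L^p(\mu^L)$ for $p<\infty$.

We use three results of [CS26].

**(A)** The process $X$ has continuous paths, does not blow up, and is reversible for $\mu^L$ (§2.5 there).

**(B)** Let $G$ be simply connected, $n=2^N$ and $t=L^2/(2n^2)$. Loop observables have the same law under $\mu_{n,t}$ and $\mu^L$ once $N$ is large. For loop observables $F_0,F_1$ and $s\in[0,1]$,
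$$\mu_{n,t}(F_0\,P^{n,t}_sF_1)\to\mu^L(F_0\,P^L_sF_1)$$
along a subsequence. This follows from the almost sure convergence of the stationary lattice dynamics proved in §10.1 there, together with Proposition 2.4 there.

**(C)** In general, $G$ has a finite cover $G_0\times G_1$, with $G_0$ a torus and $G_1$ simply connected. The stationary process for $G$ is the image of a pair of independent stationary processes for $G_0$ and $G_1$. The first of these is the additive stochastic heat equation modulo gauge transformations (§§10.2–10.3 there).

### 2.3 Main results

**Theorem 2.1 (Hypercontractivity).** *Let $G$ be compact and connected, and let $L_0>0$. There are $c,C>0$ such that the following holds for all $L\ge L_0$. Put*
$$\lambda_L=\begin{cases}c&\text{if $G$ is semisimple,}\\ cL^{-2}&\text{otherwise.}\end{cases}$$
*Then*
$$\|P^L_sf\|_{L^q(\mu^L)}\le\|f\|_{L^p(\mu^L)}\quad\text{whenever } 1<p\le q\le 1+e^{2\lambda_Ls}(p-1). \tag{2.2}$$
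*Moreover, the spectral gap of $P^L$ lies in $[\lambda_L,C\lambda_L]$.*

The inner product is arbitrary, so all couplings are covered. The setting of [CS26] is $L=1$.

**Corollary 2.2 (LSI and exponential mixing).** *Let $\mathscr E^L$ be the Dirichlet form of $P^L$. For $L\ge L_0$,*
$$\mathrm{Ent}_{\mu^L}(f^2)\le\frac2{\lambda_L}\mathscr E^L(f,f),\qquad \mathrm{Var}_{\mu^L}(P^L_sf)\le e^{-2\lambda_Ls}\,\mathrm{Var}_{\mu^L}f.$$
*If the initial law is $F\mu^L$, then the law $\nu_s$ at time $s$ satisfies*
$$2\|\nu_s-\mu^L\|_{\rm TV}^2\le\mathrm{Ent}_{\mu^L}(P_s^LF)\le e^{-2\lambda_Ls}\,\mathrm{Ent}_{\mu^L}F.$$

*Proof.* By (A), the semigroup is symmetric and strongly continuous. Differentiating (2.2) at $s=0$ with $p=2$ gives the LSI [Gro75], which implies the variance bound. Differentiating at $p=1$ with $s$ fixed gives the entropy bound for bounded $F$, and truncation extends it. The remaining inequality is Pinsker's. ∎

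Theorem 2.1 is deduced from the following lattice result.

**Theorem 2.3 (Uniform lattice LSI).** *Let $G$ be simply connected and $a_0>0$. There is $K<\infty$ such that, for all $n\ge2$ and $t>0$ with $n^2t\ge a_0$, and all smooth $f$,*
$$\mathrm{Ent}_{\mu_{n,t}}(f^2)\le K\,\mathcal E(f).$$

Each edge variable is Haar distributed, so the best constant is also bounded below uniformly in $n$ and $t$.

Sections 3–6 prove the LSI on one square, and Section 7 proves the two theorems. The properties of the action that we need are collected in the next lemma, which is proved in Appendix A.

**Lemma 2.4.** *The following hold for all $t>0$.*

1. *We have $\partial_s^2\log p_t(e^{sY}x)\ge-|Y|^2/t$ and $|\nabla\log p_t|+|\log p_t|\le C/t$.*
2. *We have $\nabla\log p_t(g_t)=-\mathbb E[B_t/t\mid g_t]$. The class function $\sigma_t=\Delta\log p_t+d/t$ satisfies $\sigma_t(g_t)=\operatorname{tr}\mathrm{Cov}(B_t/t\mid g_t)$ and $\int\sigma_t^2p_t\le C$.*
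3. *The Fisher information $\mathcal J(t)=\int|\nabla\log p_t|^2p_t$ lies in $[d/t-C,\,d/t]$.*
4. *For smooth $F>0$, we have $\mathrm{Ent}_{p_t}F\le\frac t2\int F^{-1}|\nabla F|^2p_t$.*

## 3 Conditional measures

From here to the end of Section 7.2, $G$ is simply connected, and hence semisimple.

### 3.1 Regions

A *region* $R$ is a set of plaquettes forming a rectangle, a cylinder or the whole torus. Its area $|R|$ is $t$ times the number of its plaquettes. Let $\mu_R$ be the conditional law of the interior edges of $R$ given all other edges. We write $\mathrm{Var}_R$ and $\mathrm{Ent}_R$ for the corresponding variance and entropy, and put
$$\mathcal E_R(f)=\sum_{e\text{ interior to }R}\mu_R(|\nabla_ef|^2).$$

A function is *invariant* on $R$ if gauge transformations at the interior vertices of $R$ leave it unchanged. Let $\alpha(R)$ be the least constant such that
$$\mathrm{Ent}_R(f^2)\le\alpha(R)\,\mathcal E_R(f)$$
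for every boundary condition and every invariant Lipschitz $f$. Convolution with the heat kernel in each interior edge preserves invariance. Estimates for smooth invariant functions therefore extend to Lipschitz ones.

For a rectangle $R$, the *free measure* $\mathbb P_R$ is the probability measure $\prod_{P\in R}p_t(U(\partial P))\,\mathrm dU$ on all edges of $R$, boundary included. The following are standard consequences of the semigroup property [Dri89, Lév03].

**(P1)** Integrating $\prod_{P\in R}p_t(U(\partial P))$ over the interior edges gives $p_{|R|}(U(\partial R))$ for a rectangle. For a cylinder, or a torus with a rectangle removed, it gives an average of values of the heat kernel at time equal to the area.

**(P2)** Suppose $R$ is tiled by equal squares. Under $\mathbb P_R$, each tile $S$ has law $\mathbb P_S$, and gauge-invariant functions of the different tiles are independent.

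**(P3)** If $Q\subsetneq R$ are rectangles, $\psi$ is a class function and $z=U(\partial R)$, then
$$\mu_R\big(\psi(U(\partial Q))\big)=p_{|R|}(z)^{-1}\int\psi(x)\,p_{|Q|}(x)\,p_{|R|-|Q|}(x^{-1}z)\,\mathrm dx.$$

### 3.2 The axial gauge

Let $R=[0,w]\times[0,h]$ and fix a boundary condition. Gauge transformations are isometries, so we may assume that the left, bottom and right edges equal $1$. The holonomy of the top side is then $z=U(\partial R)$.

Let $\tau_{i,j}$ be the holonomy of the vertical segment from $(i,0)$ to $(i,j)$. Let $U_{i,j}$ be the variable on the edge from $(i-1,j)$ to $(i,j)$. Put
$$g_{i,j}=\tau_{i-1,j}\,U_{i,j}\,\tau_{i,j}^{-1},\qquad 1\le i\le w,\quad 0\le j\le h.$$
Then $g_{i,0}=1$ and $g_{1,h}\cdots g_{w,h}=z$. The invariant functions are exactly the functions of the array $g$.

Under $\mu_R$, the array is independent of the interior vertical edges below the top row. It has density
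$$p_{|R|}(z)^{-1}\prod_{i=1}^w\prod_{j=1}^hp_t(g_{i,j}g_{i,j-1}^{-1}) \tag{3.1}$$
with respect to Haar measure in the variables with $j\ge1$ other than $g_{w,h}$. If $z$ is sampled from $p_{|R|}$, the columns become independent random walks. We call these the *free walks*. They represent $\mathbb P_R$ on gauge-invariant functions.

Differentiation in a horizontal edge corresponds, up to a rotation of $\mathfrak g$, to the gradient $\nabla_{i,j}$ in $g_{i,j}$. Varying the vertical edge that ends at $(i,j)$ acts by
$$g_{i,j'}\mapsto g_{i,j'}e^{-sY},\qquad g_{i+1,j'}\mapsto e^{sY}g_{i+1,j'}\qquad\text{for all }j'\ge j. \tag{3.2}$$
Write $V_{i,j}$ for the corresponding $\mathfrak g$-valued derivative. Then
$$\mathcal E_R(f)=\sum_{i,\ 0<j<h}\mu_R|\nabla_{i,j}f|^2+\sum_{0<i<w,\ j\ge1}\mu_R|V_{i,j}f|^2. \tag{3.3}$$

### 3.3 Overlapping regions

The next lemma is a version of the two-block estimates of [Ces01, BCC02].

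**Lemma 3.1.** *Let $R=R_1\cup R_2$ be regions such that $R\setminus R_1$ and $R\setminus R_2$ share no vertex. Suppose $O=R_1\cap R_2$ consists of one or two rectangles or cylinders, each of area at least $o$. Put $\Lambda=e^{C/o}$ and $\alpha=\max_i\alpha(R_i)$. Then, for invariant $f$,*
$$\mathrm{Var}_Rf\le\Lambda\,\mu_R(\mathrm{Var}_{R_1}f+\mathrm{Var}_{R_2}f), \tag{3.4}$$
$$\alpha(R)\le\big(2+\Lambda(2+\log\Lambda)\big)\alpha, \tag{3.5}$$
$$(3-2\Lambda)\,\mathrm{Ent}_R(f^2)\le\alpha\big(\mathcal E_R(f)+\mu_R\mathcal E_O(f)\big). \tag{3.6}$$

*Proof.* Let $X_i$ consist of the edge variables interior to $R$ but not to $R_i$. Then $\mu_{R_i}$ is conditioning on $X_i$. The density of $(X_1,X_2)$ is a function of $X_1$, times a function of $X_2$, times the partition function of $O$. By (P1) and Lemma 2.4(1), its density $r$ with respect to the product of the marginals lies in $[\Lambda^{-1},\Lambda]$.

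The joint law is thus a mixture of the product law, with weight $\Lambda^{-1}$, and another coupling. So the maximal correlation of $X_1$ and $X_2$ is at most $1-\Lambda^{-1}$. On centred functions, the sum of the two projections $\mu_{R_i}$ then has norm at most $2-\Lambda^{-1}$. This is (3.4).

Let $F$ be a probability density and $F_i=\mu_{R_i}F$. The entropy inequality with $\varphi=\log(F_1F_2)$ gives
$$\mathrm{Ent}_RF\le\mu_R(\mathrm{Ent}_{R_1}F+\mathrm{Ent}_{R_2}F)+\log\mu_R(F_1F_2).$$
The last term is at most $\log\Lambda$. Together with (2.1) and (3.4), this gives (3.5).

Finally, $\mu_R(F_1F_2)-1$ is the integral of $(F_1-1)(F_2-1)(r-1)$ against the product law. By Pinsker's inequality it is at most $2(\Lambda-1)\mathrm{Ent}_RF$. This gives (3.6). ∎

**Corollary 3.2.** *Fix $a_1>0$ and $b\ge1$. Let $m\ge2$ and $m^2t\ge a_1$, and let $R$ be a rectangle with both sides in $[m,bm]$. There is a family of at most $C$ squares $Q\subset R$ of side $m$ such that*
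$$\mathrm{Var}_Rf\le C\sum_Q\mu_R\mathrm{Var}_Qf,\qquad\alpha(R)\le C\alpha(Q).$$

*Proof.* If a side has length $w>m$, cover $R$ by two rectangles in which that side has length $\max(m,\lceil2w/3\rceil)\le\max(m,4w/5)$. Their overlap has area at least $a_1/3$. Apply (3.4) and (3.5), and repeat a bounded number of times. ∎

## 4 The entropy of half a rectangle

In this section $R$ is a $w\times h$ rectangle with $|R|\le1$, where $h\ge2$ is a power of two and $w\in\{h/2,h\}$. Let $R^+$ be its upper half. Fix a boundary condition and a smooth invariant $f>0$ with $\mu_Rf^2=1$, and put $\nu=f^2\mu_R$.

Let $\mathcal F_j$ be generated by the first $j$ rows of $g$. For $j<h$, the law of these rows under $\nu$ has the following density with respect to the free walks:
$$M_j=p_{|R|}(z)^{-1}\int f^2\prod_{j'>j}\prod_ip_t(g_{i,j'}g_{i,j'-1}^{-1})\,\mathrm dg_{>j}. \tag{4.1}$$

**Proposition 4.1.** *Both $\nu(\log M_{h/2})$ and $\mathrm{Ent}_R(\mu_{R^+}f^2)$ are at most $C(\mathcal E_R(f)+|R|^{-1})$.*

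We give the proof at the end of the section.

### 4.1 Transport identities

Define
$$\beta_{i,j}=\nabla_{i,j}\log M_j,\qquad \mathsf F_{i,j}=-\nabla\log p_t(g_{i,j}g_{i,j-1}^{-1}),$$
$$\eta_{i,j}=\nabla_{i,j}\log f^2,\qquad\eta'_{i,j}=V_{i,j}\log f^2.$$
The variable $\mathsf F$ is a discrete curvature, and $\beta$ is the drift of the columns under $\nu$. By (3.3), $\sum\nu(|\eta|^2+|\eta'|^2)=4\mathcal E_R(f)$.

For fixed $j$, write $\pi_i=g_{1,j}\cdots g_{i-1,j}$ and $\hat\beta_{i,j}=\mathrm{Ad}_{\pi_i}\beta_{i,j}$.

**Lemma 4.2.** *For $0<j<h$,*
$$\beta_{i,j}=\nu\Big[\mathsf F_{i,k}+\sum_{j\le j'<k}\eta_{i,j'}\,\Big|\,\mathcal F_j\Big]\qquad(j<k\le h), \tag{4.2}$$
$$\beta_{i,j}=\nu\Big[\beta_{i,k}+\sum_{j\le j'<k}\eta_{i,j'}\,\Big|\,\mathcal F_j\Big]\qquad(j<k<h), \tag{4.3}$$
$$|\hat\beta_{i+1,j}-\hat\beta_{i,j}|\le\nu\big[|\eta'_{i,j}|\,\big|\,\mathcal F_j\big]\qquad(i<w). \tag{4.4}$$

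*Proof.* Differentiating (4.1) gives (4.2) for $k=j+1$. For $j<j'<h$, integration by parts in $g_{i,j'}$ gives
$$\nu[\eta_{i,j'}-\mathsf F_{i,j'}+\mathsf F_{i,j'+1}\mid\mathcal F_j]=0.$$
This proves (4.2) for all $k$, and (4.3) follows by the tower property.

The flow (3.2) preserves both the reference measure and the heat kernel factors in (4.1). Hence
$$\beta_{i+1,j}-\mathrm{Ad}^{-1}_{g_{i,j}}\beta_{i,j}=\nu[\eta'_{i,j}\mid\mathcal F_j].$$
Applying $\mathrm{Ad}_{\pi_{i+1}}$ gives (4.4). ∎

### 4.2 The curvature bound

Fix $1\le j_0\le h/2$. Write $\mathbf E=\nu[\,\cdot\mid\mathcal F_{j_0}]$, and let $\|\cdot\|$ be the associated $L^2$ norm.

**Lemma 4.3.** *Let $\ell\ge1$ and $j_0+\ell\le j\le h-\ell$. Let $I$ be a set of $3\ell$ consecutive columns, and put*
$$a=\ell^2t,\qquad\gamma=\mathbf E\sum_{i\in I}\sum_{|j'-j|<\ell}|\eta_{i,j'}|^2+\ell\,\mathbf E\sum_{i,\,i+1\in I}|\eta'_{i,j}|^2.$$
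*Then $\mathbf E|\beta_{i,j}|\le C(a^{-1}+\gamma)$ for every $i\in I$.*

*Proof.* Put $N=(a^{-1}+\gamma)^{1/2}$, so that $N\ge1$. Split $I$ from left to right into groups $I_1,I_2,I_3$ of $\ell$ columns. The mean curvatures below and above line $j$ are
$$\phi_r^-=\ell^{-2}\sum_{i\in I_r}\sum_{j-\ell<k\le j}\mathrm{Ad}_{\pi_i}\mathsf F_{i,k},\qquad\phi_r^+=\ell^{-2}\sum_{i\in I_r}\sum_{j<k\le j+\ell}\mathrm{Ad}_{\pi_i}\mathsf F_{i,k}.$$

*Step 1: a family of flows.* Fix $r$ and a unit vector $Y\in\mathfrak g$. Put $c_k=\ell^{-2}(\ell-|k-j|)_+$ and $Y_i=\mathrm{Ad}_{\pi_i}^{-1}Y$. Consider the maps
$$g_{i,k}\mapsto e^{sc_kY_i}g_{i,k}\qquad(i\in I_r), \tag{4.5}$$
which fix all other columns. By induction on $i$, they send $\pi_i$ to $e^{sn_iY/\ell}\pi_i$, where $n_i$ counts the columns of $I_r$ to the left of $i$. Thus each $Y_i$ is unchanged, and (4.5) is a flow in $s$. Let $Z$ be its generator.

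Each column is translated by elements that depend only on earlier columns, so the flow preserves Haar measure. It moves only rows strictly between $j_0$ and $h$. With $\mathcal S=-\sum_{i,k}\log p_t(g_{i,k}g_{i,k-1}^{-1})$, we therefore have
$$\mathbf E[ZW]=\mathbf E\big[W(Z\mathcal S-Z\log f^2)\big] \tag{4.6}$$
for all smooth $W$.

Up to conjugation, the flow multiplies $2\ell^2$ plaquette variables by $e^{\pm sY_i/\ell^2}$. By Lemma 2.4(1),
$$Z\mathcal S=\langle Y,\phi_r^--\phi_r^+\rangle,\qquad Z^2\mathcal S\le2/a.$$
Since $\ell\sum_kc_k^2\le1$, Cauchy–Schwarz gives $\|Z\log f^2\|^2\le\gamma$. Taking $W=Z\mathcal S$ in (4.6), we get $\|Z\mathcal S\|^2\le2/a+\sqrt\gamma\,\|Z\mathcal S\|$. Letting $Y$ run through a basis, we conclude that
$$\|Z\mathcal S-Z\log f^2\|\le CN,\qquad\|\phi_r^--\phi_r^+\|\le CN. \tag{4.7}$$

*Step 2: the three curvatures are close.* Average (4.2), rotated by $\mathrm{Ad}_{\pi_i}$, over $i\in I_r$ and $j<k\le j+\ell$. This gives
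$$\Big\|\ell^{-1}\sum_{i\in I_r}\hat\beta_{i,j}-\nu[\phi_r^+\mid\mathcal F_j]\Big\|\le\sqrt\gamma.$$
By (4.4), $\|\hat\beta_{i,j}-\hat\beta_{i',j}\|\le\sqrt{3\gamma}$ for $i,i'\in I$. Since $\phi_r^-$ is $\mathcal F_j$-measurable, (4.7) now yields
$$\|\phi_r^--\hat\beta_{i,j}\|\le CN\qquad(i\in I,\ r=1,2,3). \tag{4.8}$$
In particular, $\|\phi_3^--\phi_1^-\|\le CN$.

*Step 3: rotating one curvature against another.* Let $(e_k)$ be an orthonormal basis of $\mathfrak g$. Let $Z_k$ generate the flow (4.5) on the middle group $I_2$ with $Y=e_k$. This flow fixes $\phi_1^-$ and sends $\phi_3^-$ to $\mathrm{Ad}_{e^{se_k}}\phi_3^-$. Put
$$\mathsf n=\frac{\phi_1^-}{(1+|\phi_1^-|^2)^{1/2}},\qquad W_k=\big\langle[e_k,\mathsf n],\,\phi_3^--\phi_1^-\big\rangle.$$
The form $\mathcal K(x,y)=\sum_k\langle[e_k,x],[e_k,y]\rangle$ is minus the Killing form. It is positive definite because $\mathfrak g$ is semisimple. Hence
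$$\sum_kZ_kW_k=\mathcal K(\mathsf n,\phi_3^-)\ge c(|\phi_1^-|-1)-C|\phi_3^--\phi_1^-|.$$
On the other hand, $\|W_k\|\le CN$, so (4.6) and (4.7) give $\mathbf E[Z_kW_k]\le CN^2$. Therefore $\mathbf E|\phi_1^-|\le CN^2$, and (4.8) completes the proof. ∎

### 4.3 Proof of Proposition 4.1

Put $\Gamma=\mathbf E\sum(|\eta|^2+|\eta'|^2)$, with the sum over all interior edges, so that $\nu(\Gamma)=4\mathcal E_R(f)$. Let $b=\min_i|\beta_{i,j_0}|$. We claim the pointwise bound
$$b\le C\big(|R|^{-1}+(\Gamma/|R|)^{1/2}\big). \tag{4.9}$$

By (4.2) with $k=j_0+1$ and Lemma 2.4(1), we have $b\le C/t+\sqrt\Gamma$. This proves (4.9) if $h\le16$ or $\Gamma\ge|R|t^{-2}$.

Otherwise, let $1\le\ell\le h/8$. Apply Lemma 4.3 to the $3\ell$ columns starting at $i$, for all $1\le i\le h/8$ and $5h/8\le j\le7h/8$. The average of $\gamma$ over these pairs is at most $C\ell^2\Gamma/h^2\le Ca\Gamma/|R|$. By (4.3),
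$$b\le\mathbf E|\beta_{i,j}|+\sum_{j'}\mathbf E|\eta_{i,j'}|.$$
Averaging this over the same pairs gives
$$b\le C\big(a^{-1}+a\Gamma/|R|+\sqrt\Gamma\big).$$
This holds pointwise for every $\ell$, so we may choose $\ell$ depending on $\Gamma$. Take the largest $\ell\le h/8$ with $\ell^2t\le(|R|/\Gamma)^{1/2}$. This proves (4.9).

By (4.4), $\max_i|\beta_{i,j_0}|\le b+\sum_i\mathbf E|\eta'_{i,j_0}|$. Now apply the tensorised form of Lemma 2.4(4) to one row at a time:
$$\nu(\log M_{h/2})\le\frac t2\sum_{j_0\le h/2}\sum_i\nu|\beta_{i,j_0}|^2\le C|R|\Big(\frac1{|R|^2}+\frac{\mathcal E_R(f)}{|R|}\Big)+Ctw^2\mathcal E_R(f).$$
Since $tw^2\le1$, this is the first bound.

For the second, $\mu_{R^+}f^2=M_{h/2}/M^0$, where $M^0$ is (4.1) for $f=1$ and $j=h/2$. By (P1), $M^0=p_{|R|/2}(U(\partial R^+))/p_{|R|}(z)$. Hence $|\log M^0|\le C/|R|$. ∎

## 5 Horizontal and vertical holonomies

Let $Q$ be a square of side $m$ and area $a=m^2t\le1$. In the axial gauge, put
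$$u=(g_{1,j}\cdots g_{m,j})_{0<j<m},\qquad v=(g_{i,m})_{1\le i\le m}.$$
Given the boundary, $u$ encodes the holonomies of the horizontal lines crossing $Q$, and $v$ encodes those of the vertical lines. Reflection in the diagonal exchanges the two. Define
$$\mathcal D_Q(f)=\mu_Q\mathrm{Var}(f\mid u)+\mu_Q\mathrm{Var}(f\mid v).$$
A *weight* on $Q$ is a function of the edges of $Q$ with values in $[0,1]$ that is invariant under all gauge transformations.

### 5.1 Resampling rows and columns

The next proof uses a Clark–Ocone formula for bridges, in the spirit of [GM98].

**Lemma 5.1.** *There is a weight $\chi$ with $\mathbb P_Q(\chi)\le Ca/\sqrt m$ such that, for all boundary conditions and all invariant $f$,*
$$\mathcal D_Q(f)\le4a\,\mathcal E_Q(f)+4\mu_Q(f^2\chi).$$

*Proof.* Put $T=mt$. Given $v$, realise the columns as independent Brownian bridges $g^i$ on $[0,T]$ with $g^i_{jt}=g_{i,j}$. Let $\mathcal G_s$ be generated by $v$ and the bridges up to time $s$. The martingale $f_s=\mathbb E[f\mid\mathcal G_s]$ is continuous and equals $f$ at time $T-t$. Its bracket is $\int\sum_i|\Theta^i_s|^2\mathrm ds$, where $\Theta_s^i$ is the gradient of $f_s$ in the current position $g^i_s$.

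We compute this gradient for $s\notin t\mathbb Z$. Let $r_0=s$, let $r_1<r_2<\dots$ be the multiples of $t$ in $(s,T]$, and put $x_k=g^i_{r_k}$. In the integral defining $f_s$, substitute
$$x_k\mapsto\exp\Big(\epsilon\,\frac{T-r_k}{T-s}\,Y\Big)x_k.$$
This fixes the endpoint. Differentiating in $\epsilon$ gives
$$\Theta^i_s=\mathbb E\Big[\sum_{s<jt<T}\frac{T-jt}{T-s}\nabla_{i,j}f\,\Big|\,\mathcal G_s\Big]+\mathrm{Cov}(f,\zeta^i_s\mid\mathcal G_s),$$
where
$$\zeta_s^i=-\sum_k\frac{r_k-r_{k-1}}{T-s}\,\nabla\log p_{r_k-r_{k-1}}(x_kx_{k-1}^{-1}).$$

By Lemma 2.4(2), $\zeta^i_s$ is the conditional expectation of $(B^i_T-B^i_s)/(T-s)$ given the $x_k$, where $B^i$ drives $g^i$. Hence
$$\operatorname{tr}\mathrm{Cov}(\zeta_s^i\mid\mathcal G_s)\le\sigma_{T-s}\big(v_i(g^i_s)^{-1}\big).$$
Both sides are continuous in $v$, so this holds for every $v$. Let $\bar\sigma_s$ be the maximum over $i$ of the right-hand side. The $\zeta^i_s$ are conditionally independent, so
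$$\sum_i|\mathrm{Cov}(f,\zeta^i_s\mid\mathcal G_s)|^2\le\bar\sigma_s\,\mathbb E[(f-f_0)^2\mid\mathcal G_s].$$

Let $\theta$ be the first time at which $\int_0^s\bar\sigma$ reaches $\frac14$, or $T-t$ if that comes first. Let $\mathcal E^{\rm hor}$ be the part of $\mathcal E_Q(f)$ coming from horizontal edges. Since $mT=a$,
$$\mathbb E(f_\theta-f_0)^2\le2a\,\mathcal E^{\rm hor}+\tfrac12\mathbb E(f-f_0)^2,\qquad\mathbb E(f-f_\theta)^2\le\mathbb E[f^2\mathbf 1_{\theta<T-t}].$$
With $\chi_v=\mathbb P(\theta<T-t\mid g)$, these bounds give
$$\mu_Q\mathrm{Var}(f\mid v)\le4a\,\mathcal E^{\rm hor}+2\mu_Q(f^2\chi_v).$$

Since $\sigma$ is a class function, $\chi_v$ is a weight. Under the free measure the $g^i$ are Brownian motions, so Lemma 2.4(2) gives $\mathbb E\bar\sigma_s\le C\sqrt m$. By Markov's inequality, $\mathbb P_Q(\chi_v)\le CT\sqrt m=Ca/\sqrt m$. Define $\chi_u$ by reflection, and take $\chi=(\chi_u+\chi_v)/2$. ∎

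### 5.2 Mutual information

Let $g^1,\dots,g^w$ be independent Brownian motions on $[0,T]$, driven by $B^1,\dots,B^w$. Their product $\mathbf u=g^1\cdots g^w$ is driven by
$$\mathrm dB=\sum_i\mathrm{Ad}_{g^1\cdots g^{i-1}}\,\mathrm dB^i. \tag{5.1}$$
There is no Itô correction, by independence. Thus $\mathbf u$ is a Brownian motion of speed $w$. We write $\mathrm{MI}$ for mutual information.

**Lemma 5.2.** *With $v=(g^i_T)_{i\le w}$ and $z=\mathbf u_T$, we have $\mathrm{MI}(\mathbf u;v\mid z)\le CwT$.*

*Proof.* Fix $s<T$. Given $v$, the process $B^i$ has drift
$$b_r^i=-\nabla\log p_{T-r}\big(g^i_T(g^i_r)^{-1}\big).$$
So $B$ is a Brownian motion of speed $w$ plus the drift $b_r=\sum_i\mathrm{Ad}_{g_r^1\cdots g_r^{i-1}}b^i_r$, which is bounded on $[0,s]$.

Without conditioning, the $b^i_r$ are centred, independent of each other, and independent of the positions at time $r$. Thus $\mathbb E|b_r|^2=w\mathcal J(T-r)$. By Girsanov's theorem and Lemma 2.4(3),
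$$\mathrm{MI}(\mathbf u_{[0,s]};v)\le\frac1{2w}\int_0^s\mathbb E|b_r|^2\,\mathrm dr\le\frac d2\log\frac T{T-s}.$$
Since $\frac{\mathrm d}{\mathrm dt}\int p_t\log p_t=-\frac12\mathcal J(t)$, we also have
$$\mathrm{MI}(\mathbf u_{[0,s]};z)=\mathbb E\log\frac{p_{w(T-s)}(z\mathbf u_s^{-1})}{p_{wT}(z)}=\frac12\int_{w(T-s)}^{wT}\mathcal J\ge\frac d2\log\frac T{T-s}-CwT.$$
As $z$ is a function of $v$, the difference of these two quantities is $\mathrm{MI}(\mathbf u_{[0,s]};v\mid z)$. The logarithms cancel, and we let $s\uparrow T$. ∎

**Corollary 5.3.** *There is a weight $\tilde\chi$ with $\mathbb P_Q(\tilde\chi)\le C\sqrt a$ such that, for all boundary conditions and all invariant $f\ge0$,*
$$\mu_Q(f^2)\le6(\mu_Qf)^2+12a\,\mathcal E_Q(f)+13\,\mu_Q(f^2\tilde\chi).$$

*Proof.* Let $r$ be the density of $(u,v)$ under $\mu_Q$ with respect to the product of its marginals. It is gauge invariant. On $\{r>2\}$ we have $r\le2(r-1)$. Pinsker's inequality, Jensen's inequality and Lemma 5.2 therefore give $\mathbb P_Q(r>2)\le C\sqrt a$.

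Put $f_u=\mu_Q[f\mid u]$ and $f_v=\mu_Q[f\mid v]$. Since $f\le\min(f_u,f_v)+|f-f_u|+|f-f_v|$,
$$f^2\le3f_uf_v+3(f-f_u)^2+3(f-f_v)^2.$$
Hence $\mu_Q(f^2\mathbf 1_{r\le2})\le6(\mu_Qf)^2+3\mathcal D_Q(f)$. Apply Lemma 5.1 and take $\tilde\chi=(\mathbf 1_{r>2}+12\chi)/13$. ∎

### 5.3 Irreducibility

Fix $a\in(0,1]$. We first place all lattice approximations of a square of area $a$ on one probability space.

For each $w$, take independent Brownian motions $g^{w,1},\dots,g^{w,w}$ on $[0,1]$ with speed $a/w$. By (5.1) and Kolmogorov's extension theorem, we can couple them so that
$$\omega(i/w,y)=g^{w,1}_y\cdots g^{w,i}_y$$
depends only on $i/w$ and $y$. For fixed $y$, the path $\omega(\cdot,y)$ extends to a Brownian motion of speed $ay$. Put
$$\mathbf u=\omega(1,\cdot),\qquad\mathbf v=\omega(\cdot,1),\qquad z=\omega(1,1).$$

For every $m$, the array $g_{i,j}=g^{m,i}_{j/m}$ consists of free walks. Its variables $u$ and $v$ are functions of $\mathbf u$ and $\mathbf v$ respectively. Lemma 5.2 and monotone convergence along $w=k!$ give
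$$\mathrm{MI}(\mathbf u;\mathbf v\mid z)<\infty. \tag{5.2}$$

We use the following result.

**Gross's ergodicity theorem** [Gro93]. *Let $(\omega_x)_{x\in[0,1]}$ be a Brownian motion on a compact, connected, simply connected Lie group. Let $\Phi(\omega)$ be square integrable. Suppose that $\Phi(k\omega)=\Phi(\omega)$ almost surely for each finite-energy path $k$ with $k_0=k_1=1$. Then $\Phi(\omega)$ is almost surely a function of $\omega_1$.*

**Lemma 5.4.** *If a bounded random variable $F$ is almost surely both a function of $\mathbf u$ and a function of $\mathbf v$, then it is almost surely a function of $z$.*

*Proof.* Let $\mathcal G_y$ be generated by all the motions up to time $y$. Put $F^w=\mathbb E[F\mid g^{w,1}_1,\dots,g^{w,w}_1]$. Since $F$ is a function of $\mathbf v$, we have $F^w\to F$ in $L^2$ along $w=k!$. For $y<1$,
$$\mathbb E[F^w\mid\mathcal G_y]=\Phi^w_y(g^{w,1}_y,\dots,g^{w,w}_y)$$
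with $\Phi_y^w$ smooth. We view $\Phi^w_y$ as a cylinder function of the path $\omega(\cdot,y)$. It converges in $L^2$ to a function $\Phi_y$ of that path, which equals $\mathbb E[F\mid\mathcal G_y]$.

Since $F$ is also a function of $\mathbf u$, we can write $F=\mathbb EF+\int_0^1\langle H_y,\mathrm dB_y\rangle$, where $B$ drives $\mathbf u$. By (5.1) and Itô's isometry,
$$\mathbb E(F^w-F)^2=a\int_0^1\epsilon_w(y)\,\mathrm dy,\qquad\epsilon_w(y)=\frac1w\sum_i\mathbb E\big|\mathrm{Ad}_{\omega(\frac{i-1}w,y)}\nabla_i\Phi^w_y-H_y\big|^2.$$
Along a subsequence, $\epsilon_w(y)\to0$ for almost every $y\in(0,1)$. Fix such a $y$.

Let $\varphi\in H_0^1([0,1],\mathfrak g)$, and put $\Delta_i\varphi=\varphi(\frac iw)-\varphi(\frac{i-1}w)$. The derivative of $\Phi_y^w$ along $\omega\mapsto e^{s\varphi}\omega$ is
$$\partial_\varphi\Phi^w_y=\sum_i\big\langle\mathrm{Ad}_{\omega(\frac{i-1}w,y)}\nabla_i\Phi^w_y-H_y,\ \Delta_i\varphi\big\rangle.$$
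We could insert $H_y$ here because $\sum_i\Delta_i\varphi=0$. Hence $\mathbb E|\partial_\varphi\Phi^w_y|^2\le\epsilon_w(y)\|\dot\varphi\|_{L^2}^2\to0$.

By Girsanov's theorem, the laws of $e^{s\varphi}\omega(\cdot,y)$ for $s\in[0,1]$ have densities bounded in $L^2$ with respect to the law of $\omega(\cdot,y)$. Integrating in $s$ and letting $w\to\infty$, we find that $\Phi_y$ is almost surely invariant under $e^\varphi$. The group of finite-energy based loops is connected because $G$ is simply connected, so the loops $e^\varphi$ generate it. By Gross's theorem, $\mathbb E[F\mid\mathcal G_y]$ is a function of $\mathbf u_y$.

Now let $\Psi$ be a bounded function of $\mathbf u_{[0,y_0]}$, with $y_0<1$. For almost every $y>y_0$ we obtain $\mathbb E[F\Psi]=\mathbb E\big[F\,\mathbb E[\Psi\mid\mathbf u_y]\big]$. The function
$$\mathbb E[\Psi\mid\mathbf u_y=x]=\frac{\mathbb E[\Psi\,p_{a(y-y_0)}(x\mathbf u_{y_0}^{-1})]}{p_{ay}(x)}$$
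is bounded and continuous on $(y_0,1]\times G$. Letting $y\uparrow1$ gives $\mathbb E[F\Psi]=\mathbb E\big[\mathbb E[F\mid z]\,\Psi\big]$. Such $\Psi$ are dense among the square integrable functions of $\mathbf u$, so $F=\mathbb E[F\mid z]$. ∎

For a square $Q$ of side $m$, area $a$ and boundary holonomy $z$, define
$$\kappa_k(m,a,z)=\sup\big\{\mathrm{Var}_Qf-k\,\mathcal D_Q(f):\ f\text{ continuous and invariant},\ |f|\le1\big\}.$$
This is a nonnegative class function of $z$. The density (3.1) is positive and continuous in $(a,z)$, so $\kappa_k$ is lower semicontinuous in $(a,z)$.

**Proposition 5.5.** *Let $\delta>0$, and let $J_0\subset(0,1]$ be a compact interval of positive length. There are an integer $k$ and a nonempty open interval $J\subset J_0$ such that*
$$\int\kappa_k(m,a,z)\,p_a(z)\,\mathrm dz\le\delta\qquad\text{for all }m\ge2\text{ and }a\in J. \tag{5.3}$$

*Proof.* First fix $a$. Let $\mathbb E_{\mathbf u},\mathbb E_{\mathbf v},\mathbb E_z$ denote conditional expectations, and put $\Pi=\mathbb E_{\mathbf u}\mathbb E_{\mathbf v}$. By Lemma 5.4 and von Neumann's theorem on alternating projections, $\Pi^q\to\mathbb E_z$ strongly in $L^2$.

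We make this convergence uniform over bounded functions. By (5.2), the law of $(\mathbf u,\mathbf v)$ given $z$ has a density $r$ with respect to the product of its marginals. Approximate $r$ by a finite sum $\sum_l\varphi_l(\mathbf u)\psi_l(\mathbf v)$ with bounded factors. We can arrange that the conditional $L^1$ error $\epsilon_0(z)$ has mean at most $\delta/12$.

For $|f|\le1$ we then have
$$\mathbb E_z\Big|\Pi f-\sum_lc_l(z)\varphi_l\Big|\le\epsilon_0(z),\qquad c_l=\mathbb E_z[\psi_lf].$$
The operator $\Pi$ commutes with multiplication by functions of $z$ and contracts conditional $L^1$ norms. Hence
$$\mathbb E_z|\Pi^{q+1}f-\mathbb E_zf|\le2\epsilon_0(z)+\sum_l\|\psi_l\|_\infty\,\mathbb E_z|\Pi^q\varphi_l-\mathbb E_z\varphi_l|=:\epsilon(z).$$
The right-hand side does not depend on $f$, and its mean is at most $\delta/4$ for large $q$.

In the conditional $L^2$ norm,
$$\|f-\Pi^{q+1}f\|\le(q+1)\big(\|f-\mathbb E_{\mathbf u}f\|+\|f-\mathbb E_{\mathbf v}f\|\big).$$
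Conditioning on $\mathbf u$ or $\mathbf v$ is finer than conditioning on $(u,z)$ or $v$. So for a lattice function $f$ with $|f|\le1$, and for almost every $z$,
$$\mathrm{Var}_Qf\le4(q+1)^2\,\mathcal D_Q(f)+4\epsilon(z).$$
Taking a countable dense family of $f$ proves the bound in (5.3) at this value of $a$, for all $m$, with $k=4(q+1)^2$.

For each $k$, the set of $a\in J_0$ at which the bound holds for all $m$ is closed, by Fatou's lemma. These sets cover $J_0$. By Baire's theorem, one of them contains an interval. ∎

## 6 The log-Sobolev inequality on a square

Fix $a_*\in(0,\frac14]$. In this section $R$ is a square whose side is a power of two, at least $2$, and whose area lies in $[a_*,4a_*]$. Constants may depend on $a_*$.

**Proposition 6.1.** *We have $\alpha(R)\le C$.*

We first prove an inequality of Nash type and deduce a defective LSI.

**Lemma 6.2.** *Let $f\ge0$ be invariant with $\mu_Rf^2=1$. Then $\mu_Rf\ge\exp\big(-C(1+\mathcal E_R(f))\big)$.*

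*Proof.* We may assume that $f$ is smooth and positive. Put $E=1+\mathcal E_R(f)$ and $\nu=f^2\mu_R$. Let $\delta\le a_*/4$ be a small constant, to be fixed below.

Let $a$ be the largest area of a dyadic subsquare of $R$ that is at most $\delta/E$. If there is no such square, let $a=t$. In both cases $a\ge\delta/(4E)$.

*Step 1: choice of a small square.* Tile the lower half of $R$ by squares of area $a$. For a tile $S$, let $R=S_0\supset S_1\supset\dots\supset S_q=S$ be its dyadic ancestors. The average over tiles of $\mu_R\mathcal E_{S_k}(f)$ is at most $2\cdot4^{-k}E$.

Let $D_S$ be the relative entropy of $\nu$ with respect to $\mathbb P_S$ on the gauge-invariant events of $S$. By (P2), relative entropy is superadditive over the tiles. Proposition 4.1 therefore gives $\sum_SD_S\le CE$.

There are $|R|/(2a)$ tiles. By Markov's inequality, one of them satisfies
$$\sum_k\mu_R\mathcal E_{S_k}(f)\le CE,\qquad D_S\le CaE. \tag{6.1}$$

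*Step 2: the entropy outside $S$.* Put $F=\mu_Sf^2$. We pass from $S_k$ to $S_{k+1}$ by two halvings $R'\supset R''$. After a lattice symmetry and a normalisation of $f$, Proposition 4.1 applies to each halving. By the chain rule for entropy,
$$\mathrm{Ent}_RF=\sum_{R'\supset R''}\mu_R\mathrm{Ent}_{R'}(\mu_{R''}f^2)\le C\sum_k\big(\mu_R\mathcal E_{S_k}(f)+|S_k|^{-1}\big)\le CE/\delta.$$
Put $\theta=4(1+\mathrm{Ent}_RF)$ and $\Omega=\{F\le e^\theta\}$. Since $\nu(\log_+F)\le1+\mathrm{Ent}_RF$, we have $\nu(\Omega)\ge\frac34$. On $\Omega$ we have $\mu_Sf\le e^{\theta/2}$, so
$$\mu_R\big((\mu_Sf)^2\mathbf 1_\Omega\big)\le e^{\theta/2}\mu_Rf. \tag{6.2}$$

*Step 3: inside $S$.* If $S$ is a single plaquette, then $\mu_Sf=f$, and (6.2) gives $\mu_Rf\ge\frac34e^{-\theta/2}$.

Otherwise $aE\le\delta$. The event $\Omega$ does not depend on the interior edges of $S$. Corollary 5.3 and (6.2) give
$$\tfrac34\le6e^{\theta/2}\mu_Rf+12\delta+13\,\nu(\tilde\chi).$$
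We have $\mathbb P_S(\tilde\chi)\le C\sqrt\delta=:e^{-\rho}$. The entropy inequality and (6.1) give
$$\rho\,\nu(\tilde\chi)\le D_S+\log\big(1+e^\rho\,\mathbb P_S(\tilde\chi)\big)\le C\delta+\log2.$$
Fix $\delta$ so small that $12\delta+13\nu(\tilde\chi)\le\frac14$. Then $\mu_Rf\ge e^{-\theta/2}/12$, and $\theta\le CE$. ∎

**Lemma 6.3.** *For invariant $f$, we have $\mathrm{Ent}_R(f^2)\le C\big(\mathcal E_R(f)+\mu_Rf^2\big)$.*

*Proof.* We use the truncation method of [BCLS95]. For invariant $\varphi\ge0$ we have $(\mu_R\varphi)^2\le\mu_R(\varphi>0)\,\mu_R\varphi^2$. Lemma 6.2 therefore gives
$$\Big(\log\frac1{\mu_R(\varphi>0)}-C\Big)\mu_R\varphi^2\le C\,\mathcal E_R(\varphi).$$
Normalise $\mu_Rf^2=1$, and apply this to $\varphi_k=\min\big((|f|-2^k)_+,2^k\big)$. Since $\mu_R(\varphi_k>0)\le4^{-k}$, we obtain
$$k\,4^k\mu_R(|f|\ge2^{k+1})\le C\,\mathcal E_R(\varphi_k)$$
for all $k$ above a constant. Sum over $k$, using $\sum_k\mathcal E_R(\varphi_k)\le\mathcal E_R(f)$. ∎

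*Proof of Proposition 6.1.* If $t$ is bounded below, then $R$ has boundedly many edges, and the Holley–Stroock lemma applies. We may therefore assume that $t$ is small. By Lemma 6.3 and (2.1), it suffices to prove a Poincaré inequality.

Let $f$ be invariant, with $\mu_Rf=0$, $\mu_Rf^2=1$ and $\mathcal E_R(f)\le1$. We must bound $\mathcal E_R(f)$ from below. By Lemma 6.3, there is a constant $M$ with $\mu_R(f^2\mathbf 1_{|f|>M})\le\frac1{16}$. The truncation $\tilde f$ of $f$ at $\pm M$ then has $\mathrm{Var}_R\tilde f\ge\frac12$.

Given $\delta>0$, take $k$ and $J$ from Proposition 5.5 with $J_0=[a_*/8,a_*/4]$. For all small $t$ there is $m\ge2$ with $m^2t\in J$ and $k/\sqrt m\le\delta$. Cover $R$ by squares $Q$ of side $m$ as in Corollary 3.2. Then
$$\frac12\le C\sum_Q\mu_R\Big(k\,\mathcal D_Q(\tilde f)+M^2\kappa_k\big(m,m^2t,U(\partial Q)\big)\Big).$$
Bound $\mathcal D_Q(\tilde f)$ by Lemma 5.1. Both $\mu_Q\chi$ and $\kappa_k$ are class functions of $U(\partial Q)$. By (P3) and Lemma 2.4(1), their means under $\mu_R$ are at most $C$ times their free means. Hence
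$$\tfrac12\le Ck\,\mathcal E_R(f)+CM^2\delta,$$
with $C$ independent of $\delta$. Choosing $\delta=1/(4CM^2)$ gives $\mathcal E_R(f)\ge c$. ∎

## 7 Proofs of the main results

### 7.1 The lattice inequality

*Proof of Theorem 2.3.* Put $a_*=\min(a_0,1)/100$. If $t\le a_*/4$, let $m$ be the power of two with $a_*\le m^2t<4a_*$. Then $m\ge2$ and $n\ge5m$.

If $t>a_*/4$, let $m=2$. The Holley–Stroock lemma then covers the $2\times2$ square, and also the whole torus when $n<10$.

In both cases we may therefore assume that $m^2t\ge a_*$, that $n\ge5m$, and that $\alpha(m,m)\le C$. Here $\alpha(w,h)$ is the constant of a $w\times h$ rectangle, and in the first case we used Proposition 6.1.

*Step 1: rectangles.* Let $b$ be a large constant, and let $w\ge bm$ and $h\ge m$. Put $k=\lfloor\sqrt{w/m}\rfloor$. The middle third of the rectangle contains $k$ vertical strips with disjoint interiors, each of width at least $w/(8k)$. Each strip has area at least $a_*\sqrt{w/m}/8$.

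Each strip is the overlap of two rectangles that cover the original one and have widths in $[w/3,2w/3]$. Averaging (3.6) over the strips gives
$$\alpha(w,h)\le\big(1+C\sqrt{m/w}\big)\max_{w/3\le w'\le2w/3}\alpha(w',h).$$
Under iteration the widths decrease geometrically, so the product of the prefactors is bounded. We reduce the width below $bm$ in this way, and then the height. Corollary 3.2 now gives $\alpha(w,h)\le C$ for all $w,h\ge m$.

*Step 2: the torus.* Cover the torus by two cylinders of height $\lceil3n/4\rceil$. Cover each cylinder by two rectangles of width $\lceil3n/4\rceil$. We can arrange that every component of every overlap has area at least $ca_0$. Two applications of (3.5) prove the theorem for gauge-invariant $f$.

*Step 3: general functions.* Put $\bar f(U)^2=\int f(U^k)^2\,\mathrm dk$, where $\mathrm dk$ is Haar measure on the gauge group. Then
$$\mathrm{Ent}_{\mu_{n,t}}(f^2)=\mathrm{Ent}_{\mu_{n,t}}(\bar f^2)+\int\mathrm{Ent}_{\mathrm dk}\big(f(U^k)^2\big)\,\mu_{n,t}(\mathrm dU).$$
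By Cauchy–Schwarz, $\mathcal E(\bar f)\le\mathcal E(f)$, so Step 2 bounds the first term. For the second, use the tensorised LSI for Haar measure and the bound
$$|\nabla_{k(x)}f(U^k)|^2\le4\sum_{e\ni x}|\nabla_ef|^2(U^k).\qquad∎$$

### 7.2 Simply connected case

Let $n=2^N$ and $t=L^2/(2n^2)$, so that $n^2t\ge L_0^2/2$. By Theorem 2.3 and [Gro75], the semigroup $P^{n,t}$ satisfies (2.2) with rate $1/K$. Let $q'$ be the conjugate exponent of $q$. For loop observables and $p,q,s$ as in (2.2),
$$|\mu_{n,t}(F_0\,P^{n,t}_sF_1)|\le\|F_0\|_{L^{q'}(\mu_{n,t})}\|F_1\|_{L^p(\mu_{n,t})}.$$
For $s\le1$, (B) allows us to pass to the limit. Loop observables are dense, so (2.2) holds for $P^L_s$ with $\lambda_L=1/K$. The semigroup property extends it to all $s$.

### 7.3 General case

Inequality (2.2) is preserved by products of independent stationary processes. It also passes to their images, since it is equivalent to a bound on two-time correlations. By (C), it remains to treat the torus factor $G_0$. This factor is trivial exactly when $G$ is semisimple.

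For $G_0$, the equation is $\partial_sA=\Delta A+\xi$ on the torus of side $L$. The orbit of $A$ is determined by its co-exact Fourier modes and by $(e^{L\bar A_1},e^{L\bar A_2})$, where $\bar A$ is the spatial mean.

The modes are independent Ornstein–Uhlenbeck processes with rates at least $4\pi^2/L^2$. The last pair is an independent standard Brownian motion on $G_0^2$. By Gaussian hypercontractivity and the LSI for Haar measure, (2.2) holds with rate $cL^{-2}$ for $L\ge L_0$.

This proves (2.2) for every $G$. The lower bound on the gap follows as in Corollary 2.2.

### 7.4 Upper bounds on the gap

Suppose $G$ is not semisimple. The central component of $\partial_1A_2-\partial_2A_1$ is gauge invariant. Its lowest non-zero Fourier modes are eigenfunctions with eigenvalue $4\pi^2/L^2$, which gives the upper bound.

Suppose $G$ is semisimple. Let $W$ be the trace, in the adjoint representation, of the holonomy around a dyadic square whose side lies in $(L_0/8,L_0/4]$ on the torus of side $L$. This observable is the same for $G$ and its universal cover, so we can compute with the cover.

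By (P1), the marginal of $\mu_{n,t}$ on a rectangle of at most half the total area is comparable to the free measure. In particular, $\mathrm{Var}\,W\ge c$.

Let $\delta>0$ be small, and take the mesh $\varepsilon=L/n$ smaller than $\delta$. Let $\bar W$ be the average of the lattice translates of $W$ by vectors in $[0,\delta]^2$. Two such squares differ from their intersection by an area $O(\delta)$. Hence $\|W-\bar W\|_{L^2}^2\le C\delta$ by (P3).

The function $\bar W$ depends on at most $C\delta/\varepsilon^2$ edges, and $|\nabla_e\bar W|\le C\varepsilon/\delta$ for each of them. Thus $\mathcal E(\bar W)\le C/\delta$, and
$$\mu_{n,t}\big(W(W-P^{n,t}_sW)\big)\le C(\delta+s/\delta).$$
Take $\delta=\sqrt s$ and pass to the limit by (B). If $\lambda$ denotes the gap of $P^L$, we obtain $1-e^{-\lambda s}\le C\sqrt s$. Fixing a small $s$ gives $\lambda\le C$. This completes the proof of Theorem 2.1. ∎

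## Appendix A Heat kernel estimates

*Proof of Lemma 2.4.* The path $e^{sY/t}g_s$ is driven by $\mathrm{Ad}_{e^{sY/t}}\mathrm dB_s+t^{-1}Y\,\mathrm ds$. By the Cameron–Martin theorem,
$$p_t(e^{-Y}x)=p_t(x)\,\mathbb E\Big[\exp\Big(\frac{\langle Y,B_t\rangle}t-\frac{|Y|^2}{2t}\Big)\,\Big|\,g_t=x\Big].$$
Take logarithms and differentiate in $Y$. The first derivative gives the formula for $\nabla\log p_t$. The second gives
$$\partial_s^2|_{s=0}\log p_t(e^{sY}x)=t^{-2}\,\mathrm{Var}\big(\langle Y,B_t\rangle\mid g_t=x\big)-|Y|^2/t.$$
This proves the formula for $\sigma_t$. It also proves the Hessian bound in (1), which is a special case of Hamilton's estimate [Ham93].

If $e^Y=1$, then $\psi(s)=\partial_s\log p_t(e^{sY}x)$ is 1-periodic, has mean zero, and satisfies $\psi'\ge-|Y|^2/t$. Hence $|\psi|\le|Y|^2/t$. Such $Y$ span $\mathfrak g$, so $|\nabla\log p_t|\le C/t$. Since $\log p_t$ vanishes somewhere, (1) follows.

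Choose a smooth map $\varphi\colon G\to\mathfrak g$ with $\varphi(1)=0$ whose differential at $1$ is the identity. Itô's formula and the Burkholder–Davis–Gundy inequality give $\|\varphi(g_t)-B_t\|_{L^4}\le Ct$. Since
$$\sigma_t(g_t)\le t^{-2}\,\mathbb E\big[|B_t-\varphi(g_t)|^2\,\big|\,g_t\big],$$
we obtain $\int\sigma_t^2p_t\le C$, which completes (2).

Integration by parts gives $\mathcal J(t)=d/t-\int\sigma_tp_t$, which proves (3). Finally, a bi-invariant metric has nonnegative Ricci curvature, so (4) is the local LSI of Bakry and Émery [BGL14, §5.5]. ∎
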